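# Hyperbolic Coxeter polytopes of minimal volume

Claude

*Autonomous unpublished manuscript*

*Abstract.* We determine the hyperbolic Coxeter polytope of least volume in every dimension $d\le 9$. It is unique, and it is a simplex. We also find the smallest compact Coxeter polytope of dimension $5$, which is a prism. In dimension $4$ we prove that the group of the simplex $[5,3,3,3]$ has the least covolume among all lattices containing at least one reflection. No arithmeticity is assumed.

## 1 Introduction

Siegel's problem asks for the least covolume of a lattice in the isometry group of $\mathbb H^d$. It was solved by Siegel [Si] for $d=2$, and by Gehring, Marshall and Martin [GM], [MM] for $d=3$. For $d\ge4$ it is open (see the survey [Ke]), and it has been studied under three kinds of additional assumptions. The first is the presence of a cusp. The smallest cusped orbifolds were found in [Me] for $d=3$, in [HK] for $d=4$, and in [Hi] for $5\le d\le 9$. The second is arithmeticity, see [Be], [BE] and [EK]. The third is to consider polytopes with prescribed angles. Compact right-angled polytopes of dimensions $3$ and $4$ are treated in [In] and [GZ], and equiangular $4$-polytopes in [Eg].

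The smallest compact arithmetic orbifolds of dimensions $4$ and $5$ come from a Coxeter simplex and a Coxeter prism. These two polytopes also have the least growth rate among compact Coxeter polytopes of their dimensions [BK]. However, to our knowledge it was not known whether they have the least volume among them. Compact Coxeter polytopes are not classified, and in these dimensions they fall into infinitely many commensurability classes [BDR].

Let $\Delta_3,\dots,\Delta_9$ and $\Pi$ be the simplices and the prism listed in the Appendix. In particular, $\Delta_4=[5,3,3,3]$. We prove the following.

**Main Theorem.**

1) *For $3\le d\le9$, the simplex $\Delta_d$ is the unique Coxeter polytope of least volume in $\mathbb H^d$.*

2) *The prism $\Pi$ is the unique compact Coxeter polytope of least volume in $\mathbb H^5$.*

3) *A lattice in $\operatorname{Isom}\mathbb H^4$ containing a reflection has covolume at least $\pi^2/10800$. Equality holds only for the reflection group of $\Delta_4$.*

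Hyperbolic Coxeter simplices exist exactly for $d\le 9$, and the smallest Coxeter polygon is a triangle. This gives the following.

**Corollary.** *In every dimension containing a hyperbolic Coxeter simplex, the smallest Coxeter polytope is a simplex. A hyperbolic $4$-orbifold of volume less than $\pi^2/10800$, if there is one, has singular set of codimension at least $2$.*

For non-compact polytopes with $d\ne7$, part 1) follows from [Me], [HK] and [Hi], and we claim no novelty for $d=3$. In part 3) the reflections need not generate a subgroup of finite index. We do not settle Siegel's problem for lattices without reflections, and we do not find the smallest compact polytopes for $d\ge6$.

The proof rests on the induction used by Felikson and Tumarkin [FT2] to classify polytopes with one pair of disjoint facets. They examine elliptic subdiagrams in a fixed order, so that the first one present has no good neighbors. The corresponding face is then a Coxeter polytope of smaller dimension (see [Bo], [All]), and its neighbors are controlled by Vinberg's local determinants [V1]. We use the same local determinants to measure the distances from the face to its neighbors. This gives a tube around the face, and the induction on diagrams becomes an induction on volumes. Estimating volumes by tubes and horoballs is classical, see [Me], [GM] and [Hi].

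Section 2 contains the tube estimate and the choice of the face. In Section 3 we treat non-compact polytopes, then compact ones in increasing dimension, and finally lattices in dimension $4$. The extremal polytopes are collected in the Appendix.

## 2 Technical tools

For Coxeter diagrams and the names of elliptic and parabolic diagrams we follow [V2]. The terminology for neighbors is that of [FT2].

### 2.1 Notation

We realize $\mathbb H^d$ in $\mathbb R^{d,1}$ and identify a node of the diagram $\Sigma(P)$ with the outer unit normal of its facet. The *weight* of the edge $xy$ is $-(x,y)$. It is $\cos\frac\pi m$ for an edge labeled by $m$, and it exceeds $1$ for a dotted edge. Thus a non-zero weight is at least $\frac12$.

Let $S_0$ be an elliptic subdiagram, and let $W(S_0)$ be its finite reflection group. A node $y\notin S_0$ joined with $S_0$ is a *neighbor* of $S_0$. It is *good* if the subdiagram $\langle S_0,y\rangle$ spanned by $S_0$ and $y$ is elliptic. The other nodes outside $S_0$ are *non-neighbors*. We put $\varphi=(1+\sqrt5)/2$ and write $\beta_k$ for the volume of the unit ball in $\mathbb R^k$.

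Besides the volumes quoted in the Appendix, we use the following facts.

* **(A)** The diagram of a compact Coxeter polytope is connected and has no parabolic subdiagrams. An ideal vertex of a Coxeter $d$-polytope of finite volume corresponds to a parabolic subdiagram of rank $d-1$ [V2].
* **(B)** Compact right-angled polytopes exist only for $d\le4$ [PV]. Their volume exceeds $4.3$ for $d=3$ [In]. For $d=4$ it is at least $\pi^2/12$, since it equals $\frac{4\pi^2}3\chi$, where the orbifold Euler characteristic $\chi$ lies in $\frac1{16}\mathbb Z$.
* **(C)** A discrete subgroup of $\operatorname{Isom}\mathbb H^2$ has covolume at least $\pi/42$ [Si]. A discrete subgroup of $\operatorname{Isom}\mathbb H^3$ has covolume greater than $0.0195$ [GM], [MM]. A non-cocompact lattice in $\operatorname{Isom}\mathbb H^4$ has covolume at least $\pi^2/1440$ [HK].

The next statement is [FT1, Lemma 1]. We include a proof because we also need it for polytopes with infinitely many facets.

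**Lemma 2.1.1.** *If some facets of a Coxeter polytope $P$ bound a polytope $P'$ of finite volume, then $P=P'$.*

*Proof.* The normal of any other facet has non-positive products with the normals of $P'$. Hence it lies in the cone over $P'$, which contains no vector of positive square. ∎

### 2.2 Faces without good neighbors

In Sections 2.2 and 2.3, $P$ is a Coxeter polytope whose diagram has no parabolic subdiagrams. It may have an infinite, locally finite set of facets.

Let $S_0$ be a connected elliptic subdiagram of order $k$. Let $V_0$ be the span of its nodes, and let $E=V_0^\perp\cap\mathbb H^d$. The dimension of $E$ is $n=d-k$. Every point of $\mathbb H^d$ has the form
$$p=q\cosh\rho+u\sinh\rho,\qquad q\in E,\quad u\in V_0,\quad |u|=1,\quad\rho\ge0. \tag{1}$$
In these coordinates the volume element is $\cosh^n\!\rho\,\sinh^{k-1}\!\rho\;d\rho\,du\,dq$.

Define $\omega_s\in V_0$ by $(\omega_s,t)=-\delta_{st}$ for $s,t\in S_0$. The matrix of products $(\omega_s,\omega_t)$ is inverse to the Gram matrix of $S_0$, so all its entries are positive. The vectors $\omega_s$ span a chamber $C\subset V_0$ of $W(S_0)$. We put $w=\min|\omega_s|$.

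The projection of a node $y\notin S_0$ to $V_0$ is $y_0=\sum c_s\omega_s$, where $c_s$ is the weight of $ys$. Hence $|y_0|$ increases with each $c_s$. The local determinant of $\langle S_0,y\rangle$ at $y$ is
$$\det\langle S_0,y\rangle/\det S_0=1-|y_0|^2 .$$
So a neighbor is good if and only if $|y_0|<1$, and $|y_0|=1$ is excluded.

Suppose now that $S_0$ has no good neighbors. For a neighbor $y$ put $a_y=\sqrt{|y_0|^2-1}$, and let $a=\inf a_y$. The vector $y-y_0$ has square $-a_y^2$. An interior point (1) of $P$ has $u\in C$ and $(p,y)<0$, so $(q,y-y_0)<0$. Therefore $y=y_0+a_yz_y$ for a point $z_y\in E$. For every point (1) we obtain
$$(p,y)=(u,y_0)\sinh\rho-a_y\cosh\rho\,\cosh\operatorname{dist}(q,z_y). \tag{2}$$

**Lemma 2.2.1.** *Let $S_0$ have no good neighbors, and let $Q=P\cap E$.*

1) *$Q$ is the Coxeter $n$-polytope cut out of $E$ by the non-neighbors of $S_0$.*

2) *$P$ contains every point* (1) *with $q\in Q$, $u\in C$ and $\sinh\rho<a$. No such point lies on the facet of a neighbor.*

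3) *Let $Q$ be a segment with ends given by the nodes $x_1,x_2$. Let $y$ be a neighbor, and let $c_i$ be the weight of $yx_i$. Then $z_y\in Q$, and the distance from $z_y$ to the $i$-th end is $\operatorname{arcsinh}(c_i/a_y)$. The length of $Q$ is at least $(1+4a^2)^{-1/2}$.*

*Proof.* By (2), $(p,y)\le\sqrt{1+a_y^2}\,\sinh\rho-a_y\cosh\rho$. This is negative when $\sinh\rho<a_y$. For a non-neighbor $x$ we have $(p,x)=(q,x)\cosh\rho$, and for $s\in S_0$ we have $(p,s)=(u,s)\sinh\rho$. This proves 1) and 2). Note that an interior point of $P$ projects to an interior point of $Q$.

In 3) we have $-c_i=(y,x_i)=a_y(z_y,x_i)$, which gives the position of $z_y$. At least one $c_i$ is non-zero, so the length is at least $\operatorname{arcsinh}\frac1{2a_y}\ge(1+4a_y^2)^{-1/2}$. This holds for every neighbor $y$. ∎

Put
$$\theta=\frac{\beta_k\,a^k}{|W(S_0)|},\qquad \theta_1=\frac{\theta}{\sqrt{1+4a^2}},\qquad\theta_0=\frac{\theta}{\sqrt{1+a^2}} .$$
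All three are increasing functions of $a$.

**Lemma 2.2.2.** *Let $P$ be compact, and let $S_0$ have no good neighbors. Then*
$$\operatorname{vol}P\ge\theta\operatorname{vol}Q\ \ (n\ge2),\qquad \operatorname{vol}P\ge\theta_1\ \ (n=1),\qquad \operatorname{vol}P\ge\theta_0\ \ (n=0).$$

*Proof.* The unit vectors of $C$ form a set of measure $k\beta_k/|W(S_0)|$. We integrate over the set in Lemma 2.2.1(2), using the variable $s=\sinh\rho$:
$$\operatorname{vol}P\ge\operatorname{vol}Q\cdot\frac{k\beta_k}{|W(S_0)|}\int_0^a(1+s^2)^{(n-1)/2}s^{k-1}\,ds .$$
Here a point has volume $1$. The integral is at least $a^k/k$ for $n\ge1$, and at least $a^k/(k\sqrt{1+a^2})$ for $n=0$. For $n=1$ apply Lemma 2.2.1(3). ∎

### 2.3 The choice of the face

Suppose that $P$ is not right-angled. The *leading* subdiagram $S_0$ is a subdiagram of the first type in the following list that occurs in $\Sigma(P)$:

* $H_4$;
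* $G_2^{(m)}$ with $m\ge6$;
* $H_3$;
* $G_2^{(5)}$;
* $F_4$;
* $B_k$ with $k\ge2$ as large as possible;
* a connected elliptic diagram with simple edges only, of the largest possible order.

We call a neighbor $y$ of a diagram of the type $H_4$ *close* if together they span the diagram $[5,3,3,3]$.

**Lemma 2.3.1.** *The leading subdiagram has no good neighbors, and $a^2$ satisfies the bound in Table 1. Moreover:*

1) *if $S_0=H_4$, then $a_y^2=\varphi$ for a close neighbor, and $a_y^2>4.2$ for any other neighbor;*

2) *if $S_0=H_3$, then $a_y^2>1.36$ unless $\langle S_0,y\rangle$ is $[5,3,4]$ or $[3,5,3]$.*

**Table 1.** Leading subdiagrams.

| $S_0$ | order of $W(S_0)$ | $w^2$ | lower bound for $a^2$ |
|---|---|---|---|
| $H_4$ | $14400$ | $4\varphi^2$ | $\varphi$ |
| $G_2^{(m)}$, $m\ge7$ | $2m$ | $1/\sin^2\frac\pi m$ | $w^2/4-1$ |
| $G_2^{(6)}$ | $12$ | $4$ | $1$ |
| $H_3$ | $120$ | $\varphi+2$ | $0.8$ |
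| $G_2^{(5)}$ | $10$ | $1/\sin^2\frac\pi5$ | $0.44$ |
| $F_4$ | $1152$ | $4$ | $2$ |
| $B_k$ | $2^kk!$ | $2$ | $0.7$ $(k=2)$, $0.95$ $(k=3)$, $1$ $(k\ge4)$ |
| $A_k$ | $(k+1)!$ | $2k/(k+1)$ | $w^2-1$ |
| $D_k$ | $2^{k-1}k!$ | $2$ | $1$ |
| $E_6$, $E_7$, $E_8$ | $51840$, $2903040$, $696729600$ | $8/3$, $3$, $4$ | $w^2-1$ |

*Proof.* Let $y$ be a neighbor. We bound $|y_0|^2$ from below. The nodes of a linear diagram are numbered $t_1,t_2,\dots$ along the line, and we write $\omega_i$ for $\omega_{t_i}$.

**Type $H_4$.** Let $t_1t_2$ be labeled by $5$. The values of $|\omega_i|^2$ are $54.8\ldots$, $82.2\ldots$, $37.8\ldots$ and $4\varphi^2$. A close neighbor has $|y_0|^2=\varphi^2$. Any other neighbor is joined with one of $t_1,t_2,t_3$, or is joined with $t_4$ by an edge of weight at least $1/\sqrt2$. Hence $|y_0|^2\ge2\varphi^2>5.2$.

**Type $G_2^{(m)}$.** We always have $|y_0|^2\ge w^2/4$, which settles $m\ge7$. For $m=6$ a single simple edge gives the parabolic diagram $\widetilde G_2$. For $m=5$ it gives $H_3$, which is absent. In all other cases $|y_0|^2\ge w^2/2$.

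**Type $H_3$.** Let $t_1t_2$ be labeled by $5$. The values of $|\omega_i|^2$ are $7.85\ldots$, $10.47\ldots$ and $3.618\ldots$. A single simple edge $yt_3$ gives $H_4$, which is absent. A single double edge $yt_3$ gives $[5,3,4]$, with $|y_0|^2>1.8$. A single simple edge $yt_1$ gives $[3,5,3]$, with $|y_0|^2>1.96$. In all other cases $|y_0|^2\ge3.618\cos^2\frac\pi5>2.36$.

In the remaining cases every edge of $\Sigma(P)$ is simple, double or dotted.

**Type $F_4$.** The values of $|\omega_i|^2$ are $4,12,12,4$, and $(\omega_1,\omega_4)=2\sqrt2$. An edge to $t_2$ or $t_3$, a dotted edge, or edges to both $t_1$ and $t_4$ give $|y_0|^2\ge3$. A single simple or double edge to an end produces $\widetilde F_4$ or $\widetilde C_3$, which is impossible.

**Type $B_k$.** Let $t_{k-1}t_k$ be the double edge. In an orthonormal basis, $\omega_i=\sqrt2(e_1+\dots+e_i)$ for $i<k$, and $\omega_k=e_1+\dots+e_k$. A single simple edge produces $B_{k+1}$, $F_4$ or a parabolic subdiagram of the type $\widetilde B$. A single double edge produces a subdiagram of the type $\widetilde C$. All of these are absent. A dotted edge gives $|y_0|^2>2$. Two edges give
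$$|y_0|^2\ge\tfrac14\min_{i\ne j}|\omega_i+\omega_j|^2\ge\min\Bigl(\tfrac52,\ \tfrac{k+2+2\sqrt2}4\Bigr).$$

**Types $A_k$, $D_k$, $E_k$.** Now every edge is simple or dotted. A connected diagram with simple edges only and no parabolic subdiagrams is elliptic. By the maximality of $S_0$, the node $y$ is joined with $S_0$ by a dotted edge. Hence $|y_0|^2>w^2$. ∎

Substituting Table 1 into the definitions of $\theta,\theta_1,\theta_0$ gives Table 2. For $G_2^{(7)}$ we use $a^2>0.32$. For $G_2^{(m)}$ with $m\ge8$ we use $a^2>m^2/40-1$, and the resulting bounds increase with $m$.

**Table 2.** Lower bounds for a leading subdiagram of order $k$. An asterisk means that the types $H_3$ and $H_4$ are excluded.

| $k$ | $\theta$ | $\theta_1$ | $\theta_0$ |
|---|---|---|---|
| 2 | $0.071$ | $0.047$ | |
| 3 | $0.024$ | $0.012$ | $0.05^{*}$ |
| 4 | $8.9\cdot10^{-4}$ | $0.0057^{*}$ | $0.009^{*}$ |
| 5 | $1.3\cdot10^{-3}$ | $6.1\cdot10^{-4}$ | $9.6\cdot10^{-4}$ |
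| 6 | $1.1\cdot10^{-4}$ | $5.0\cdot10^{-5}$ | $7.9\cdot10^{-5}$ |
| 7 | $7.3\cdot10^{-6}$ | $3.2\cdot10^{-6}$ | $5.1\cdot10^{-6}$ |
| 8 | | $1.3\cdot10^{-7}$ | $2.3\cdot10^{-7}$ |
| 9 | | | $1.2\cdot10^{-8}$ |

## 3 Proof of the Main Theorem

We first dispose of non-compact polytopes. Then we treat compact ones, using in each dimension the bounds already proved in smaller dimensions. Part 3) is proved in Section 3.6.

### 3.1 Non-compact polytopes

For a connected parabolic diagram $X$ of rank $r$, let $\mu(X)$ be the volume of the corresponding Euclidean simplex, scaled so that its largest altitude is $\frac12$. The standard description of alcoves gives
$$\mu(\widetilde A_r)=\frac{2^{-r/2}\sqrt{r+1}}{(r+1)!},\quad \mu(\widetilde B_r)=\frac{2^{1-3r/2}}{r!},\quad \mu(\widetilde C_r)=\frac{2^{-r}}{r!},\quad \mu(\widetilde D_r)=\frac{2^{2-3r/2}}{r!},$$
$$\mu(\widetilde G_2)=\frac1{8\sqrt3},\quad \mu(\widetilde F_4)=\frac1{2304},\quad \mu(\widetilde E_r)=\frac{2^{-r/2}\sqrt{9-r}}{|W(E_r)|}.$$

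In the types $\widetilde B,\widetilde D,\widetilde E,\widetilde F$, an altitude which is not the largest is at most $1/\sqrt2$ times the largest. For these types, let $X^+$ be the diagram obtained by attaching a new node, by a simple edge, to a node whose facet has the largest altitude. For a disconnected parabolic diagram we define $\mu$ as the product over the components.

**Lemma 3.1.1.** *Let $3\le d\le9$, and let $P\ne\Delta_d$ be a non-compact Coxeter $d$-polytope of finite volume. Then $\operatorname{vol}P>\operatorname{vol}\Delta_d$.*

*Proof.* Place an ideal vertex of $P$ at infinity in the upper half-space model, and let $X$ be its parabolic subdiagram. The vertical facets cut out a product $A$ of Euclidean simplices. The other facets are hemispheres. Scale so that the largest of them, $y$, has radius $1$. Then $P$ contains $A\times[1,\infty)$, so
$$\operatorname{vol}P\ge\operatorname{vol}A/(d-1).$$

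The distance from the center of $y$ to a vertical facet $s$ is the weight $c_s$ of $ys$, and the center lies in $A$. If $h_s$ are the altitudes of one factor of $A$, then $\sum c_s/h_s=1$, the sum being over the facets of this factor. So the largest altitude of each factor is at least $\frac12$, and $\operatorname{vol}A\ge\mu(X)$. Table 3 compares $\mu(X)$ with $(d-1)\operatorname{vol}\Delta_d$.

**Table 3.** Parabolic diagrams of rank $d-1$.

| $d$ | upper bound $b_d$ for $(d-1)\operatorname{vol}\Delta_d$ | lower bound for $\mu$, $X$ disconnected | connected $X$ with $\mu(X)\le b_d$ |
|---|---|---|---|
| 3 | $0.0718$ | $0.25$ | none |
| 4 | $0.0028$ | $0.036$ | none |
| 5 | $7.4\cdot10^{-4}$ | $5.2\cdot10^{-3}$ | $\widetilde F_4$ |
| 6 | $2.0\cdot10^{-4}$ | $2.1\cdot10^{-4}$ | $\widetilde B_5,\widetilde D_5$ |
| 7 | $1.14\cdot10^{-5}$ | $3.1\cdot10^{-5}$ | $\widetilde B_6,\widetilde D_6,\widetilde E_6$ |
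| 8 | $1.5\cdot10^{-7}$ | $2.0\cdot10^{-6}$ | $\widetilde E_7$ |
| 9 | $3.8\cdot10^{-10}$ | $2.1\cdot10^{-8}$ | $\widetilde E_8$ |

Only the eight diagrams of the last column remain. If $\langle X,y\rangle\ne X^+$, then the largest altitude of $A$ is at least $1/\sqrt2$. Hence $\operatorname{vol}A\ge2^{(d-1)/2}\mu(X)$, and this exceeds $b_d$ in all eight cases.

If $\langle X,y\rangle=X^+$, then this is a diagram of a simplex of finite volume [JKRT]. By Lemma 2.1.1, $P$ is that simplex. Five of these simplices are $\Delta_5,\dots,\Delta_9$. The simplex $\widetilde B_6^+$ has volume $2.72\ldots\cdot10^{-6}>\operatorname{vol}\Delta_7$ [JKRT]. The simplices $\widetilde D_5^+$ and $\widetilde D_6^+$ are doubles of $\widetilde B_5^+=\Delta_6$ and $\widetilde B_6^+$. ∎

In Sections 3.2–3.5, $P$ is a compact Coxeter polytope. By (B) we may assume that $P$ is not right-angled. We denote by $S_0$ its leading subdiagram and by $k$ the order of $S_0$. We apply Lemma 2.2.2 and Table 2 without further mention.

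### 3.2 Dimension 3

**Lemma 3.2.1.** *If $d=3$ and $P\ne\Delta_3$, then $\operatorname{vol}P>\operatorname{vol}\Delta_3$.*

*Proof.* If $S_0\ne H_3$, then $\operatorname{vol}P\ge0.047$. Let $S_0=H_3$. If $\Sigma(P)$ contains $[5,3,4]$ or $[3,5,3]$, then $P$ is one of these tetrahedra by Lemma 2.1.1. The first is $\Delta_3$, and the second has volume $0.0390\ldots$ [JKRT]. Otherwise $a^2>1.36$, and $\theta_0>0.036$. ∎

### 3.3 Dimension 4

**Lemma 3.3.1.** *If $d=4$ and $P\ne\Delta_4$, then $\operatorname{vol}P>\operatorname{vol}\Delta_4$.*

*Proof.* If $k=2$, then $\operatorname{vol}P\ge0.071\cdot\pi/42>0.005$. If $k\ge3$ and $S_0\ne H_4$, then $\operatorname{vol}P\ge0.009$. If $S_0=H_4$, then $S_0$ has no close neighbor by Lemma 2.1.1. Hence $a^2>4.2$, and $\theta_0>0.0026$. ∎

### 3.4 Dimension 5

**Lemma 3.4.1.** *If $d=5$ and $P\ne\Pi$, then $\operatorname{vol}P>\operatorname{vol}\Pi$.*

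*Proof.* Suppose that $S_0\ne H_4$. For $k=2,3,4,5$ the lower bounds for $\operatorname{vol}P$ are
$$0.071\cdot0.0358,\qquad0.024\cdot\pi/42,\qquad0.0057,\qquad9.6\cdot10^{-4}.$$
Each exceeds $\operatorname{vol}\Pi$. If $S_0=H_4$ has no close neighbor, then $a^2>4.2$ and $\theta_1>1.4\cdot10^{-3}$.

So let $S_0=H_4$ have a close neighbor $y$. The face $Q$ is a segment. We use the notation $x_i,c_i$ of Lemma 2.2.1(3).

**Case (1):** $c_1,c_2\in\{0,\frac12,\frac1{\sqrt2}\}$.

Let $P'$ be the polytope bounded by the seven facets of $\langle S_0,y,x_1,x_2\rangle$. The hyperplane orthogonal to $Q$ at $z_y$ is orthogonal to the five facets of $\langle S_0,y\rangle$. It cuts $P'$ into two parts, the $i$-th of which has empty interior if $c_i=0$.

If $c_i=\frac12$, the $i$-th part is $\Pi$. If $c_i=\frac1{\sqrt2}$, it is the compact prism based on $[5,3,3,3,4]$, see [Ka]. This prism properly contains a copy of $\Pi$, since it is obtained by moving the facet $x_i$ along $E$ away from $z_y$.

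Thus $P'$ is compact, and $P=P'$ by Lemma 2.1.1. It properly contains a copy of $\Pi$ unless $P=\Pi$.

**Case (2):** some $c_i\ge\cos\frac\pi5$.

The length of $Q$ is at least $\operatorname{arcsinh}(\cos\frac\pi5/\sqrt\varphi)>0.599$. We enlarge the cross-section of the tube. Let $T$ be the set of pairs $(\rho,u)$ with
$$u\in C,\qquad(u,y_0)\tanh\rho\le\sqrt\varphi .$$
In polar coordinates on $\mathbb H^4$, the set $T$ is the simplex $\Delta_4$, with its vertex of the type $H_4$ at the origin.

We claim that $P$ contains every point (1) with $q\in Q$ and $(\rho,u)\in T$. Only the inequalities given by neighbors need to be checked. All close neighbors have the same projection $y_0=\omega_4/2$, so their inequalities hold by (2).

The cosines of the angles between $\omega_4$ and $\omega_1,\omega_2,\omega_3$ are $0.925\ldots$, $0.934\ldots$ and $0.951\ldots$. Hence $(u,y_0)\ge0.92\,\varphi$ for all unit vectors $u\in C$. It follows that $\tanh\rho<0.86$ on $T$, and so $\sinh^2\rho<2.9<4.2$. By (2) and Lemma 2.3.1(1), the inequalities of the other neighbors hold too. This proves the claim, and therefore
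$$\operatorname{vol}P>0.599\int_T\cosh\rho\;d\mathrm{vol}_4 .$$

Among subsets of the cone over $C$ with a given volume, this integral is smallest for a sector $\rho\le R$. The volume of the sector is
$$\frac{2\pi^2}{14400}\Bigl(\frac{\cosh^3R}3-\cosh R+\frac23\Bigr).$$
It equals $\operatorname{vol}\Delta_4=\pi^2/10800$ when $\cosh R=\sqrt3$. The integral over this sector is $\frac{2\pi^2}{14400}\cdot\frac{\sinh^4R}4=\frac{\pi^2}{7200}$. Thus $\operatorname{vol}P>8.2\cdot10^{-4}>\operatorname{vol}\Pi$. ∎

### 3.5 Dimensions 6 to 9

**Lemma 3.5.1.** *For $d=6,7,8,9$, the volume of $P$ is at least $6.4\cdot10^{-5}$, $5.1\cdot10^{-6}$, $2.3\cdot10^{-7}$ and $1.2\cdot10^{-8}$ respectively.*

*Proof.* By (C) and the preceding lemmas, compact Coxeter polytopes of dimensions $2,3,4,5$ have volume greater than $0.074$, $0.0358$, $9.1\cdot10^{-4}$ and $7.6\cdot10^{-4}$ respectively. We obtain the following lower bounds, computing the columns from left to right.

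| $k$ | $d=6$ | $d=7$ | $d=8$ | $d=9$ |
|---|---|---|---|---|
| 2 | $6.4\cdot10^{-5}$ | $5.3\cdot10^{-5}$ | $4.5\cdot10^{-6}$ | $3.6\cdot10^{-7}$ |
| 3 | $8.5\cdot10^{-4}$ | $2.1\cdot10^{-5}$ | $1.8\cdot10^{-5}$ | $1.5\cdot10^{-6}$ |
| 4 | $6.5\cdot10^{-5}$ | $3.1\cdot10^{-5}$ | $8.0\cdot10^{-7}$ | $6.7\cdot10^{-7}$ |
| 5 | $6.1\cdot10^{-4}$ | $9.6\cdot10^{-5}$ | $4.6\cdot10^{-5}$ | $1.1\cdot10^{-6}$ |
| 6 | $7.9\cdot10^{-5}$ | $5.0\cdot10^{-5}$ | $8.1\cdot10^{-6}$ | $3.9\cdot10^{-6}$ |
| 7 | | $5.1\cdot10^{-6}$ | $3.2\cdot10^{-6}$ | $5.4\cdot10^{-7}$ |
| 8 | | | $2.3\cdot10^{-7}$ | $1.3\cdot10^{-7}$ |
| 9 | | | | $1.2\cdot10^{-8}$ |

The lemma follows by taking the minimum in each column. ∎

These four bounds exceed the volumes of $\Delta_6,\dots,\Delta_9$, and $\operatorname{vol}\Pi>\operatorname{vol}\Delta_5$. Together with Lemma 3.1.1, this proves parts 1) and 2) of the Main Theorem.

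### 3.6 Lattices in dimension 4

Let $\Gamma\subset\operatorname{Isom}\mathbb H^4$ be a lattice containing a reflection, and let $v$ be its covolume. By (C) we may assume that $\Gamma$ is cocompact. We assume that $\Gamma$ is not the reflection group of $\Delta_4$ and prove that $v>9.14\cdot10^{-4}>\pi^2/10800$.

Let $W$ be the normal subgroup generated by all reflections of $\Gamma$, and let $P$ be a chamber of $W$. It may have infinitely many facets. Since $\Gamma$ has no parabolic elements, $\Sigma(P)$ has no parabolic subdiagrams.

Let $S_0$ be the leading subdiagram, or any single node if $P$ is right-angled. In both cases $S_0$ has no good neighbors. It has at least one neighbor, since a non-trivial normal subgroup of a lattice preserves no proper subspace. By cocompactness, the distances between disjoint mirrors form a discrete set bounded away from $0$. So $a>0$ also in the right-angled case, and there the infimum is attained.

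Let $\Gamma_E$ be the stabilizer of $E$, and let $K$ be the kernel of its action on $E$. Define $D$ by $\sinh D=aw$.

**Lemma 3.6.1.**

1) *A mirror at distance less than $\operatorname{arcsinh}a$ from $E$ is a mirror of $W(S_0)$ or of the group generated by the non-neighbors of $S_0$. In particular, its normal lies in $V_0$ or in $V_0^\perp$.*

2) *If $\gamma\in\Gamma$ and $\operatorname{dist}(E,\gamma E)<D$, then $\gamma E=E$ or $\gamma V_0\perp V_0$.*

3) *We have*
$$v\ge\frac{\operatorname{vol}(E/\Gamma_E)}{\lfloor4/k\rfloor}\cdot\frac{k\beta_k}{|K|}\int_0^{D/2}\cosh^{4-k}\!\rho\,\sinh^{k-1}\!\rho\,d\rho . \tag{3}$$

4) *The index of $W(S_0)$ in $K$ is at most $2$ for $A_4$ and $F_4$, at most $3$ for $D_4$, and equal to $1$ otherwise.*

*Proof.* 1) The product of the two groups preserves the open tube of radius $\operatorname{arcsinh}a$ around $E$. It moves every point of the tube into the set of Lemma 2.2.1(2). So the tube is covered by the images of $P$ under this product, and the facets of neighbors do not enter it.

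2) Take $p\in E$ at distance $\rho<D$ from $\gamma E$. Multiplying $\gamma$ on the right by an element of $W(S_0)$, we may assume that $\gamma^{-1}p$ has the form (1) with $u\in C$. Write $u=\sum h_s\omega_s$ with $h_s\ge0$. All products $(\omega_s,\omega_t)$ are positive, so $h_s\le1/w$. Hence
$$|(p,\gamma s)|=h_s\sinh\rho<a\qquad\text{for all }s\in S_0 .$$
By 1), each $\gamma s$ lies in $V_0$ or in $V_0^\perp$. Since $S_0$ is connected, they all lie in the same one of these spaces.

3) Consider the open tubes of radius $D/2$ around the distinct subspaces $\gamma E$. By 2), tubes with a common point have pairwise orthogonal spaces $\gamma V_0$. So a point lies in at most $\lfloor4/k\rfloor$ tubes. The integral over $\mathbb H^4/\Gamma$ of the number of tubes containing a point is the volume of one tube modulo $\Gamma_E$. This gives (3).

4) By 1), the reflections of $K$ are those of $W(S_0)$. Thus $K=W(S_0)\rtimes K'$, where $K'$ preserves $C$ and contains no reflection. The group $K'$ acts faithfully on the diagram $S_0$. A symmetry exchanging exactly two nodes would be a reflection, and the statement follows. ∎

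Put $\kappa=\cosh(D/2)$, so that $\kappa^2=\frac12\bigl(1+\sqrt{1+a^2w^2}\bigr)$.

**Lemma 3.6.2.** *If $P$ is not right-angled, then $v>10^{-3}$.*

*Proof.* We consider the three possible orders of $S_0$.

**Case (1):** $k=2$.

Let the edge of $S_0$ be labeled by $m\ge3$. By (C) and (3),
$$v\ge\frac{\pi^2(\kappa^3-1)}{252\,m}.$$
For $m=3,4,5,6$, Table 1 gives $\kappa^3>1.15,\ 1.43,\ 1.40,\ 2.05$ respectively. For $m\ge7$, the bound $a^2\ge w^2/4-1$ gives $\kappa\ge w/2>m/2\pi$. In all cases $(\kappa^3-1)/m>0.05$, so $v>1.9\cdot10^{-3}$.

**Case (2):** $k=3$.

Here $E$ is a line. We show that any element $g\in\Gamma_E$ acting on $E$ as a non-trivial translation moves it by a distance $t\ge(1+4a^2)^{-1/2}$.

Suppose first that $S_0$ has a non-neighbor. Then $g$ permutes the points where mirrors cross $E$. So $Q$ is a segment, these points are spaced by its length, and Lemma 2.2.1(3) applies.

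Otherwise $Q=E$. Multiplying $g$ by an element of $W(S_0)$, we may assume that $g$ preserves $C$, and hence $P$. Then $g^2$ is trivial on $V_0$. For every neighbor $y$, the nodes $y$ and $g^2y$ are distinct, so
$$0\ge(y,g^2y)=1-2a_y^2\sinh^2t .$$
This again gives the bound.

Thus $E/\Gamma_E$ has length at least $\frac12(1+4a^2)^{-1/2}$, and (3) gives
$$v\ge\frac{2\pi\,(\kappa^2-1)^{3/2}}{3\,|W(S_0)|\,\sqrt{1+4a^2}} .$$
The right-hand side increases with $a$. Indeed, the logarithmic derivative with respect to $\log a$ exceeds $\frac32$ for the numerator and is less than $1$ for the denominator. For $H_3$, $B_3$ and $A_3$, Table 1 gives $v>2.8\cdot10^{-3}$, $4.1\cdot10^{-3}$ and $3.2\cdot10^{-3}$ respectively.

**Case (3):** $k=4$.

Now (3) reads
$$v\ge\frac{2\pi^2(\kappa-1)^2(\kappa+2)}{3\,|K|}. \tag{4}$$
Two types need a better bound for $a$.

Let $S_0=H_4$. If it has a close neighbor, then $P=\Delta_4$ by Lemma 2.1.1. This simplex has no symmetries, so $\Gamma=W$, contrary to the assumption. Hence $a^2>4.2$.

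Let $S_0=A_4$ and $|K|=240$, so that an element $g\in K$ preserves $P$ and reverses $S_0$. We claim that $a^2\ge1$. Every neighbor $y$ is joined with $S_0$ by a dotted edge. The values of $|\omega_i|^2$ are $\frac85,\frac{12}5,\frac{12}5,\frac85$, and the smallest of the products is $(\omega_1,\omega_4)=\frac25$. So $|y_0|^2<2$ is possible only if $y_0=c\,\omega_1$ or $y_0=c\,\omega_4$, with $1<c^2<\frac54$. In that case
$$(y,gy)=\tfrac25c^2-a_y^2=1-\tfrac65c^2\in\bigl(-\tfrac12,0\bigr).$$
No edge has such a weight, and the claim follows.

Inequality (4) now gives the following bounds.

| $S_0$ | order of $K$ at most | $a^2$ at least | $v$ greater than |
|---|---|---|---|
| $H_4$ | $14400$ | $4.2$ | $1.6\cdot10^{-3}$ |
| $F_4$ | $2304$ | $2$ | $1.6\cdot10^{-3}$ |
| $B_4$ | $384$ | $1$ | $1.5\cdot10^{-3}$ |
| $D_4$ | $576$ | $1$ | $1.03\cdot10^{-3}$ |
| $A_4$ | $120$ | $0.6$ | $1.5\cdot10^{-3}$ |
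| $A_4$ | $240$ | $1$ | $1.7\cdot10^{-3}$ |

This completes the proof. ∎

**Lemma 3.6.3.** *If $P$ is right-angled, then $v>9.5\cdot10^{-4}$.*

*Proof.* Here $E$ is a mirror, $|K|=2$ and $\sinh D=a$. Put $v'=\operatorname{vol}(E/\Gamma_E)$. Then (3) gives $v\ge v'D/8$. If $a\ge0.4$, then $D>0.39$, and (C) gives $v>9.5\cdot10^{-4}$.

Let $a<0.4$, so that $D>0.97a$. We show that $v'>0.036/a$, which implies $v>4\cdot10^{-3}$.

Take a neighbor $y$ with $a_y=a$, and put $z=z_y$. Let $g\in\Gamma_E$ move $z$ by a distance $\delta>0$. Composing $g$ with the reflection in $E$ if necessary, we may assume that it preserves the sides of $E$. Then
$$(y,gy)=1-2a^2\sinh^2(\delta/2)<1 .$$
Distinct mirrors of a right-angled group are orthogonal or disjoint, so $(y,gy)\le0$.

Define $R$ by $\sinh R=1/(a\sqrt2)$. We have shown that the balls of radius $R$ in $E$ around the points of the orbit of $z$ have disjoint interiors. We have $R>1.33$ and $2R<0.86\sinh^2R$. Hence such a ball has volume
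$$\pi(\sinh2R-2R)>1.14\,\pi\sinh^2R>1.75/a^2 .$$
Let $F$ be the stabilizer of $z$ in $\Gamma_E/K$. Then $v'>1.75/(a^2|F|)$. If $|F|\le120$, this exceeds $0.036/a$.

Suppose that $|F|>120$. By the classification of finite subgroups of $O(3)$, the rotations of $F$ about some line $L\ni z$ form a group of order $m\ge|F|/4>30$. In particular, $v'>0.43/(ma^2)$.

Let $f$ be the rotation by $2\pi/m$ about $L$, and let $f'$ be a conjugate of $f$ in $\Gamma_E/K$ with a different axis. Let $\ell$ be the distance between the axes. Since $m>5$ and there are no parabolic elements, $f$ and $f'$ generate a non-elementary discrete group. Jørgensen's inequality [J] states that
$$|\operatorname{tr}^2f-4|+|\operatorname{tr}[f,f']-2|\ge1 .$$
Put $\sigma=\sin\frac\pi m$. The first term equals $4\sigma^2$. The second equals $4\sigma^4|\sinh\lambda|^2\le4\sigma^4\cosh^2\ell$, where $\lambda$ is the complex distance between the axes. It follows that
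$$\cosh\ell\ge\frac{\sqrt{1-4\sigma^2}}{2\sigma^2},\qquad\text{and hence}\qquad\sinh^2\frac\ell2>0.024\,m^2 .$$

So the images of $L$ have disjoint tubes of radius $t$ in $E$, where $\sinh^2t=0.024\,m^2$. The pointwise stabilizer of $L$ has order at most $2m$. Translations along $L$ move $z$ by at least $2R$, so the quotient of $L$ by its stabilizer has length at least $R$. Therefore
$$v'\ge\frac{\pi R\sinh^2t}{2m}>0.05\,m .$$
Multiplying the two bounds for $v'$, we obtain $v'>0.14/a$. ∎

Lemmas 3.6.2 and 3.6.3 prove part 3) of the Main Theorem.

## Appendix

The table lists the extremal polytopes. A symbol $[p,q,\dots]$ denotes a linear diagram with these labels. The volumes of the simplices are taken from [JKRT], and the volume of $\Pi$ from [EK]. The function $L$ is the Dirichlet $L$-function of the non-trivial character modulo $3$. The polytopes $\Delta_3$, $\Delta_4$ and $\Pi$ are compact, and the others are not.

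| Polytope | Diagram | Volume |
|---|---|---|
| $\Delta_3$ | $[5,3,4]$ | $0.035885\ldots$ |
| $\Delta_4$ | $[5,3,3,3]$ | $\pi^2/10800\approx9.139\cdot10^{-4}$ |
| $\Delta_5$ | $\widetilde F_4^+=[3,3,3,4,3]$ | $7\zeta(3)/46080\approx1.826\cdot10^{-4}$ |
| $\Delta_6$ | $\widetilde B_5^+$: the new node is attached to an end of the fork | $\pi^3/777600\approx3.987\cdot10^{-5}$ |
| $\Delta_7$ | $\widetilde E_6^+$: three simple arms of lengths $2,2,3$ | $\sqrt3\,L(4)/860160\approx1.893\cdot10^{-6}$ |
| $\Delta_8$ | $\widetilde E_7^+$: three simple arms of lengths $1,3,4$ | $\pi^4/4572288000\approx2.130\cdot10^{-8}$ |
| $\Delta_9$ | $\widetilde E_8^+$: three simple arms of lengths $1,2,6$ | $\zeta(5)/22295347200\approx4.651\cdot10^{-11}$ |
| $\Pi$ | $[5,3,3,3,3]$, with one more node joined to the last node by a dotted edge | $\approx7.673\cdot10^{-4}$ |
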